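\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\ed}{\mathrm{d}}
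\newcommand{\ov}{\overline}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Harmonic maps into the round sphere in degrees below the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A harmonic map of degree $d$ from a closed Riemann surface of genus $\ga$ to the round sphere is conformal as soon as $|d|\geq\ga$. We study existence in the remaining degrees. For every $\ga\geq2$ and an open dense set of conformal structures, we show that each degree $|d|\leq\ga-1$ contains a non-conformal harmonic map. Hence on a generic surface every homotopy class of maps to $\Sp^2$ has a harmonic representative, and these degrees have infinitely many. In genus two we prove that every homotopy class has a harmonic representative for every conformal structure. All the maps we construct are smooth limits of $\al$-harmonic maps.
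\end{abstract}

\section{Introduction}

The basic existence problem for harmonic maps asks which homotopy classes contain a critical point of the Dirichlet energy
$$E(u)=\frac12\int_\Si|\nabla u|^2\,\ed\Si .$$
For maps between closed oriented surfaces every class contains a minimiser, unless the target is a sphere \cite{L78a,SU81}. For the round sphere $\Sp^2$, a map of degree $d\geq1$ minimises $E$ in its class exactly when it is holomorphic. Many classes therefore have no minimiser; degree one never has one if $\Si$ has positive genus.

Sacks and Uhlenbeck \cite{SU81} approach existence through the functionals
$$E_\al(u)=\frac12\int_\Si(2+|\nabla u|^2)^\al\,\ed\Si,\qquad\al>1,$$
whose critical points, the $\al$-harmonic maps, exist in every class. Their method yields a harmonic map in a given class when no bubble forms as $\al\downarrow1$. Sharp \cite{S24} describes what happens in degree one and positive genus when $E_\al\leq|\Si|+4\pi+\delta(\Si)$: a bubble always forms, and the holomorphic one-forms of $\Si$ determine its position and scale. Rupflin \cite{R21} treats almost harmonic maps in this regime, and Lamm, Malchiodi and Micallef \cite{LMM20} treat $\al$-harmonic maps from the sphere. These results leave the underlying question open. Does the class contain a harmonic map at some higher energy, and can $\al$-harmonic maps converge to it?

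Let $\ga$ be the genus of $\Si$. Eells and Wood \cite{EW76} proved that a harmonic map of degree $|d|\geq\ga$ is conformal, by which we mean holomorphic or antiholomorphic. In that range existence is a classical question on meromorphic functions; for instance a torus has no harmonic map of degree one. For each $\ga$ and $|d|\leq\ga-1$, Lemaire \cite{L78a,L78b} used symmetry to find \emph{some} Riemann surface with a non-conformal harmonic map of degree $d$; see also the survey \cite{EL78}, and \cite{AJ19} for further examples of degree zero. Gauss maps of periodic constant mean curvature surfaces give more examples. In particular Ammann \cite{A09} produces such surfaces whenever a spin-conformal invariant of $\Si$ is below its spherical value. The resulting harmonic map has degree $\ga-1$ minus the number of zeros of a spinor, and in higher genus that number is not determined; see also \cite{KMP}. To our knowledge it was not known in any genus $\ga\geq2$ whether the conformal structures admitting a harmonic map of degree one are even dense.

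In this article we solve the existence problem for generic conformal structures in every genus, and for all conformal structures in genus two. Throughout, $\ga\geq2$, $\T_\ga$ is Teichm\"uller space, and $E_\al$ is computed with the hyperbolic metric.

\begin{definition}
A non-constant harmonic map $u:\Si\to\Sp^2$ is \emph{non-degenerate} if all its Jacobi fields are induced by rotations of $\Sp^2$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\ga\geq2$ and $\Lambda<\infty$. There is an open dense set $\mathcal U_\Lambda\subset\T_\ga$ such that, for every $\Si\in\mathcal U_\Lambda$ and every integer $|d|\leq\ga-1$, there is a non-conformal, non-degenerate harmonic map $u:\Si\to\Sp^2$ with
$$\deg u=d\qquad\text{and}\qquad E(u)>\Lambda .$$
Moreover there are $\al$-harmonic maps which converge smoothly to $u$ as $\al\downarrow1$.
\end{theorem}

The range of degrees is optimal by \cite{EW76}, and we obtain the following answer to the existence problem.

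\begin{corollary}\label{cor:main}
For $\Si$ in an open dense subset of $\T_\ga$, every homotopy class of maps $\Si\to\Sp^2$ contains a harmonic map. For $\Si$ in a dense $G_\delta$ subset, each class with $|d|\leq\ga-1$ contains a sequence of harmonic maps whose energies tend to infinity.
\end{corollary}

The following observation guides the proof. Suppose a harmonic map $u$ vanishes at $p$, in a stereographic coordinate, and attach a bubble by adding $\la/z$ near $p$. The energy changes by $4\pi-16\pi\re(\la\,\ov{u_{\bar z}(p)})+o(|\la|)$. For this to be stationary in both $\la$ and $p$, the function $u_{\bar z}$ should have a \emph{double} zero at $p$. Now a holomorphic one-form $\om$ with suitable periods defines a harmonic map into the equator, and its $\bar\partial$-derivative has the same zeros as $\om$. A one-form can have up to $\ga-1$ double zeros, which is exactly the range left open by Eells and Wood.

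We show that bubbles can be attached at any set of these zeros, after a small change of conformal structure, provided that a linear equation has only its obvious solutions. To do so we rewrite the problem as a first-order system for which a bubble of size zero is a smooth solution. We check the linear condition on one explicit flat surface. Analytic continuation and the orbit closure theorem of Eskin, Mirzakhani and Mohammadi \cite{EMM} then carry it to a dense set of conformal structures.

Our second result has no genericity assumption, and its proof is variational.

\begin{theorem}\label{thm:hyp}
Every hyperelliptic surface of genus $\ga\geq2$ admits a non-conformal harmonic map $u:\Si\to\Sp^2$ with
$$\deg u=\ga-1\qquad\text{and}\qquad E(u)<4\pi(\ga+1).$$
It is the smooth limit of a sequence of $\al_k$-harmonic maps with $\al_k\downarrow1$.
\end{theorem}

\begin{corollary}\label{cor:two}
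On every closed Riemann surface of genus two, every homotopy class of maps to $\Sp^2$ contains a harmonic map. In degree one there is such a map with $4\pi<E(u)<12\pi$.
\end{corollary}

\begin{remark}
The bubbling found in \cite{S24} is thus a feature of low energies: in genus two the constant $\delta(\Si)$ there must be less than $8\pi$. For $\ga\geq3$ we do not decide whether the exceptional set in Corollary \ref{cor:main} contains a surface missing some degree $|d|\leq\ga-1$, and we make no claim about its measure.
\end{remark}

\paragraph{Outline of the paper}
Section \ref{sec:prelim} introduces the singularity models and the background results. Section \ref{sec:proof} deduces the main theorems from the three sections that follow it. In Section \ref{sec:open} we deform non-degenerate models into harmonic maps, and in Section \ref{sec:dense} we show that such models are dense. Section \ref{sec:exp} contains the two strict energy inequalities behind Theorem \ref{thm:hyp}. The appendix records the form of the implicit function theorem that we use.

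\section{Preliminaries}\label{sec:prelim}

We identify $\Sp^2$ with $\C\cup\{\infty\}$, with metric $\varrho(w)|\ed w|^2$ where $\varrho(w)=4(1+|w|^2)^{-2}$. Integrals of expressions in a local holomorphic coordinate $z$ are taken against the Euclidean area element of that coordinate. Set
$$E'(u)=\int_\Si\varrho(u)|u_z|^2,\qquad E''(u)=\int_\Si\varrho(u)|u_{\bar z}|^2 .$$
The difference of the two integrands is the Jacobian of $u$, so
\begin{equation}\label{eq:deg}
E'-E''=4\pi\deg u,\qquad E=E'+E''=4\pi\deg u+2E''.
\end{equation}
In particular $E''(u)<4\pi$ forces $\deg u\geq0$. A map is harmonic when
\begin{equation}\label{eq:hm}
\tau(u):=u_{z\bar z}-\frac{2\bar u\,u_zu_{\bar z}}{1+|u|^2}=0 .
\end{equation}

\subsection{Definition of the singularity models}

\begin{definition}
A \emph{model} is a pair $(\Si,\om)$, where $\Si$ has genus $\ga$ and $\om$ is a holomorphic one-form with $\ga-1$ double zeros such that all periods of $\re\om$ lie in $2\pi\Z$. We write $P$ for the set of zeros and $A(\om)$ for the area of the flat metric $|\om|^2$.
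\end{definition}

Away from $P$ we use coordinates $\zeta=x+iy$ with $\om=\ed\zeta$. Near $p\in P$ we use a coordinate $z$ centred at $p$ with $\om=z^2\ed z$, and we fix disjointly supported cut-off functions $\chi_p$ equal to one near $p$. By the period condition $x$ is a smooth function $\Si\to\R/2\pi\Z$, and $\ed x$ vanishes on $P$. The map $e^{2ix}$ into the equator is harmonic, with energy $2A(\om)$.

For $D\subset P$ let $\K_D$ be the real vector space of smooth functions $h:\Si\sm D\to\C$ such that
\begin{equation}\label{eq:jac}
h_{\zeta\bar\zeta}+\re h=0\qquad\text{on }\Si\sm P,
\end{equation}
and such that near each $p\in D$
\begin{equation}\label{eq:pole}
h=\frac{\la_p}{z}+\tilde h,\qquad\text{with }\la_p\in\C,\quad\tilde h\text{ smooth},\quad\tilde h_{\bar z}(p)=0 .
\end{equation}
These functions play the role of Jacobi fields along $e^{2ix}$ with a bubble of size zero at each point of $D$. The space $\K_D$ always contains $i$, $\cos2x$ and $\sin2x$.

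\begin{definition}
A model is \emph{non-degenerate} if $\K_D=\mathrm{span}_\R\{i,\cos2x,\sin2x\}$ for every $D\subset P$, including $D=\emptyset$.
\end{definition}

\subsection{Odd maps on hyperelliptic surfaces}

Let $\Si$ be hyperelliptic, with involution $\iota$, and let $W$ be the set of $2\ga+2$ fixed points of $\iota$. A continuous map $u:\Si\to\Sp^2$ is \emph{odd} if $u\circ\iota=-u$. It then sends $W$ into $\{0,\infty\}$, and we put
$$n(u)=\min\big\{\#(W\cap u^{-1}(0)),\ \#(W\cap u^{-1}(\infty))\big\}.$$
For $0\leq j\leq\ga-1$ let $\CC_j$ be the set of smooth odd maps with $\deg u=j$ and $n(u)>j$, and set
\begin{equation}\label{eq:inf}
E_*=\inf\{E''(u):u\in\CC_0\cup\dots\cup\CC_{\ga-1}\}.
\end{equation}
No element of $\CC_j$ is holomorphic, since it is non-constant, has degree $j$ and has more than $j$ zeros.

\subsection{Background results}

If $u$ is harmonic and not holomorphic, then the conjugate of $\bar\partial u$ is a non-zero holomorphic section of a line bundle of degree $2\ga-2-2\deg u$ \cite{EW76}. So $\bar\partial u$ has that many zeros, counted with multiplicity.

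\begin{theorem}[\cite{SU81}]\label{thm:SU}
For $\al>1$ close to $1$, critical points of $E_\al$ in $W^{1,2\al}(\Si,\Sp^2)$ are smooth. If $\al_k\downarrow1$ and $u_k$ are $\al_k$-harmonic with $E_{\al_k}(u_k)$ bounded, then a subsequence converges smoothly away from a finite set to a smooth harmonic map $u:\Si\to\Sp^2$. If also $E(u_k)\to E(u)$, the convergence is smooth on $\Si$.
\end{theorem}

Let $\mathcal H$ be the moduli space of all pairs $(\Si,\om)$ in which $\om$ has $\ga-1$ double zeros, and let $\mathcal H_1$ be its unit area locus. The class $[\om]\in H^1(\Si,P;\C)$ gives local orbifold coordinates on $\mathcal H$, called period coordinates. The group $GL^+(2,\R)$ acts on $\mathcal H$ by acting linearly on the flat coordinates $(x,y)$. We refer to \cite{Z06} for these facts.

\begin{theorem}[{\cite[Theorem 2.1, Proposition 2.16]{EMM}}]\label{thm:EMM}
The orbit of a point of $\mathcal H_1$ under the upper triangular subgroup of $SL(2,\R)$ has the same closure as its $SL(2,\R)$-orbit. This closure is a properly immersed submanifold, and the cone over it is given locally in period coordinates by complex linear subspaces defined over $\R$. Only countably many such closures occur.
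\end{theorem}

By conjugation the same holds for the lower triangular subgroup.

\section{Proof of the main theorems, granted the technical results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Composing with a reflection of $\Sp^2$, we may assume $0\leq d\leq\ga-1$. We may also assume $\Lambda>0$. Let $\mathcal U_{\Lambda,d}$ be the interior of the set of surfaces in $\T_\ga$ that carry a non-conformal, non-degenerate harmonic map of degree $d$ and energy greater than $\Lambda$.

By Proposition \ref{prop:open}, the closure of $\mathcal U_{\Lambda,d}$ contains every surface underlying a non-degenerate model with $A(\om)>\Lambda$. By Proposition \ref{prop:dense} these surfaces are dense. Hence $\mathcal U_\Lambda=\bigcap_d\mathcal U_{\Lambda,d}$ is open and dense. The $\al$-harmonic approximation is Lemma \ref{lem:alpha}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
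Proposition \ref{prop:strict} gives $E_*<4\pi$. Choose $j$ with $\inf_{\CC_j}E''=E_*$. For $\al>1$, minimise $E_\al$ among odd maps in $W^{1,2\al}$ with degree $j$ and $n>j$. These two conditions are open and closed among odd maps in the uniform topology, so a minimiser $u_\al$ exists and is critical for odd variations. Since $\iota$ and $w\mapsto-w$ are isometries, $u_\al$ is $\al$-harmonic. For $\al$ near $1$ it is smooth, and for every $v\in\CC_j$
$$|\Si|+E(u_\al)\leq E_\al(u_\al)\leq E_\al(v)\longrightarrow|\Si|+E(v)\qquad\text{as }\al\downarrow1 .$$
Thus $E''(u_\al)\to E_*$. By Theorem \ref{thm:SU}, along a sequence $\al\downarrow1$ the maps $u_\al$ converge to a smooth odd harmonic map $u$ away from a finite set $S$, which we enlarge to contain $W$. We have $E''(u)\leq E_*<4\pi$, so $j':=\deg u\geq0$.

\medskip
\noindent\textbf{Claim:} $j'\leq j$ and $n(u)>j'$.

\medskip
Fix a small $\delta>0$ with $E_*<4\pi-\pi\delta^2$. Take disjoint geodesic discs $B_p$, $p\in S$, such that $u(\ov{B_p})$ lies in the open $\delta$-ball about $u(p)$. For $\al$ near $1$ this ball also contains $u_\al(\partial B_p)$. Let $d_p$ be the degree of $u_\al|_{B_p}$ over the points outside the ball. Computing degrees over a point outside all these balls gives
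$$j=j'+\sum_{p\in S}d_p .$$
If some $d_p$ were negative, the area formula would give $E''(u_\al)\geq4\pi-\pi\delta^2$. So all $d_p\geq0$ for $\al$ near $1$, and $j'\leq j$.

Suppose $p\in W$ and $u_\al(p)\neq u(p)$. Replacing both maps by their reciprocals if necessary, $u_\al(p)=0$ and $u(p)=\infty$. In a coordinate with $z\circ\iota=-z$, the set $\{|u_\al|<1\}\cap B_p$ is a symmetric neighbourhood of $0$, compactly contained in $B_p$. Borsuk's theorem on odd maps shows that $d_p$ is odd, so $d_p\geq1$. Hence $u$ and $u_\al$ differ at no more than $j-j'$ points of $W$, and $n(u)\geq n(u_\al)-(j-j')>j'$. This proves the Claim.

\medskip
Therefore $u\in\CC_{j'}$, and it attains the infimum \eqref{eq:inf}. If $j'\leq\ga-2$, Lemma \ref{lem:glue} would give an element of $\CC_{j'+1}$ with smaller $E''$. So $j'=j=\ga-1$. By \eqref{eq:deg},
$$E(u_\al)\to E(u)=4\pi(\ga-1)+2E_*<4\pi(\ga+1),$$
and the convergence is smooth by Theorem \ref{thm:SU}. The map $u$ is not holomorphic because it lies in $\CC_{\ga-1}$, and it is not antiholomorphic because its degree is positive.
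\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:main} and \ref{cor:two}]
Every surface has meromorphic functions of each degree $d\geq\ga+1$, with a single pole at a non-Weierstrass point. A surface of genus two is hyperelliptic, so it has one of degree two. A non-hyperelliptic surface has one of degree $\ga$, obtained by projecting its canonical curve from $\ga-2$ general points of the curve. For $\ga\geq3$ these surfaces form an open dense set.

The first part of Corollary \ref{cor:main} now follows from Theorem \ref{thm:main}, and the second holds on $\bigcap_{k\in\mathbb N}\mathcal U_k$. Corollary \ref{cor:two} follows from Theorem \ref{thm:hyp} and \eqref{eq:deg}.
\end{proof}

\section{Harmonic maps close to a model}\label{sec:open}

\begin{proposition}\label{prop:open}
Let $(\Si,\om)$ be a non-degenerate model, $0\leq d\leq\ga-1$ and $\eps>0$. Every neighbourhood of $\Si$ in $\T_\ga$ contains a non-empty open set of surfaces, each of which carries a non-conformal, non-degenerate harmonic map $u$ of degree $d$ with $|E(u)-4\pi d-2A(\om)|<\eps$.
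\end{proposition}

\subsection{A first-order system}

Fix $D\subset P$ with $d$ points. Let $L=\mathcal O(D)$, let $\sigma$ be its holomorphic section with divisor $D$, and let $K$ be the canonical bundle. We consider smooth Beltrami differentials $\mu$ with $|\mu|<1$ which vanish near $P$. The surface whose $(1,0)$-forms are spanned by $\ed z+\mu\,\ed\bar z$ is denoted by $\Si_\mu$.

The unknowns are a $(0,1)$-form $a\,\ed\bar z$, a section $b\,\ed z$ of $K\otimes L^{-2}$ and a section $\Phi=(\Phi_1,\Phi_2)$ of $L\oplus L$. We write them in local holomorphic frames of $L$, always using the frame $\sigma$ near the support of $\mu$. With $\Phi^*=(\bar\Phi_2,-\bar\Phi_1)$, the system is
\begin{equation}\label{eq:sys}
\begin{aligned}
\F&:=\Phi_{\bar z}-\mu\Phi_z+a\Phi-(1-|\mu|^2)\,\bar b\,|\Phi|^2\Phi^*=0,\\
\G&:=b_{\bar z}-(\mu b)_z-2ab=0 .
\end{aligned}
\end{equation}
Here $\F\,\ed\bar z$ is a globally defined form with values in $L\oplus L$, and $\G\,\ed\bar z\wedge\ed z$ is one with values in $L^{-2}$. When $d=\ga-1$ this amounts to the cubic Dirac equation of \cite{A09}. In general the first equation describes a quaternionic holomorphic line bundle in the sense of \cite{FLPP}, where such bundles are associated to harmonic maps into $\Sp^2$. For us the point is that \eqref{eq:sys} stays regular where $\Phi$ vanishes.

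The system is invariant under the action of $SU(2)$ on $\Phi$, and under
\begin{equation}\label{eq:gauge}
(a,b,\Phi)\mapsto(a-f_{\bar z}+\mu f_z,\ e^{-2f}b,\ e^f\Phi),\qquad f:\Si\to\C .
\end{equation}

\begin{lemma}\label{lem:equiv}
Let $\Phi$ be smooth and nowhere zero, and put $u=\Phi_1/\Phi_2:\Si_\mu\to\Sp^2$. There is a unique pair $(a,b)$ with $\F=0$. For this pair the tension field of $u$ is a smooth nowhere vanishing multiple of $\bar\G$. Moreover
$$\deg u=d,\qquad E''(u)=4\int_\Si(1-|\mu|^2)|b|^2|\Phi|^4 .$$
\end{lemma}

\begin{proof}
The first claim holds because $\Phi$ and $\Phi^*$ form a basis at each point. The degree is $d$ because $u^*\mathcal O(1)\cong L$. If $\xi$ is a holomorphic coordinate on $\Si_\mu$, then $\partial_{\bar z}-\mu\partial_z=(1-|\mu|^2)\ov{\xi_z}\,\partial_{\bar\xi}$. Replacing $z$, $a$, $b$ by $\xi$, $a/((1-|\mu|^2)\ov{\xi_z})$, $b/\xi_z$ reduces the local computation to the case $\mu=0$. By $SU(2)$-invariance we may work where $\Phi_2\neq0$. Then $\F=0$ gives
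$$u_{\bar z}=\frac{\bar b\,|\Phi|^4}{\Phi_2^2}=\bar b\,\bar\Phi_2^2(1+|u|^2)^2,\qquad\partial_z\bar\Phi_2=-\bar a\bar\Phi_2-b|\Phi|^2\Phi_1 .$$
The first identity gives the formula for $E''$. Differentiate it in $z$. The two terms containing $|b|^2$ cancel, since $u\,\ov{u_{\bar z}}/(1+|u|^2)=b|\Phi|^2\Phi_1/\bar\Phi_2$. We are left with $\tau(u)=\bar\G\,\bar\Phi_2^2(1+|u|^2)^2$.
\end{proof}

\begin{lemma}\label{lem:noether}
For all $(\mu,a,b,\Phi)$ of class $C^1$ and all $M\in\mathfrak{su}(2)$,
\begin{equation}\label{eq:noether}
\re\int_\Si\Big(b\det(M\Phi,\F)+\tfrac12\,\G\det(M\Phi,\Phi)\Big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $q=\det(M\Phi,\Phi)$. The bilinear form $\det(M\cdot,\cdot)$ is symmetric because $M$ is trace-free, and $\det(M\Phi,\Phi^*)=-\langle M\Phi,\Phi\rangle$ for the Hermitian product. So the integrand equals
$$\tfrac12\big((bq)_{\bar z}-(\mu bq)_z\big)+(1-|\mu|^2)|b|^2|\Phi|^2\langle M\Phi,\Phi\rangle .$$
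The first term integrates to zero, by Stokes' theorem for the one-form $bq(\ed z+\mu\,\ed\bar z)$. The second is purely imaginary.
\end{proof}

\subsection{Linearisation at the model}

Put $e=(e^{ix},e^{-ix})$, so that $e^*=(e^{ix},-e^{-ix})$ and
$$e_\zeta=e_{\bar\zeta}=\tfrac i2e^*,\qquad e^*_{\bar\zeta}=\tfrac i2e,\qquad(e^*)^*=-e,\qquad\langle e,e^*\rangle=0,\qquad|e|^2=2 .$$
For $\mu=0$ the system has the smooth solution
$$a_0=0,\qquad b_0\,\ed z=-\tfrac i4\,\om\,\sigma^{-2},\qquad\Phi_0=\sigma e .$$
Note that $b_0$ is holomorphic and non-zero on $D$, precisely because the zeros of $\om$ are double. The section $\Phi_0$ vanishes exactly on $D$.

We write variations of this solution as $\dot a$, $\dot b=kb_0$ and $\dot\Phi=\sigma(fe+he^*)$. For smooth variations, $f$ and $h$ are smooth on $\Si\sm D$, while $zf$, $zh$ and $k$ are smooth near each point of $D$.

\begin{lemma}\label{lem:lin}
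If $(\dot\mu,\dot a,\dot b,\dot\Phi)$ is a smooth solution of the linearised system, with $\dot\mu=0$ near $P$, then $h$ satisfies \eqref{eq:pole} at every $p\in D$, and
\begin{equation}\label{eq:linh}
h_{\zeta\bar\zeta}+\re h=i\re\dot\mu_\zeta\qquad\text{on }\Si\sm P .
\end{equation}
\end{lemma}

\begin{proof}
In the coordinate $\zeta$ and the frame $\sigma$ we have $b_0=-i/4$. The variation of $\bar b|\Phi|^2\Phi^*$ is therefore $\frac i2\big((\bar k+f+2\bar f)e^*-\bar he\big)$. Put $m=k+2f$. The $e$- and $e^*$-components of $\dot\F=0$, and the equation $\dot\G=0$, read
\begin{equation}\label{eq:three}
f_{\bar\zeta}+\dot a+i\re h=0,\qquad h_{\bar\zeta}=\tfrac i2(\bar m+\dot\mu),\qquad k_{\bar\zeta}=\dot\mu_\zeta+2\dot a .
\end{equation}
The first and third give $m_{\bar\zeta}=\dot\mu_\zeta-2i\re h$. Differentiating the second in $\zeta$ now gives \eqref{eq:linh}.

Near $p\in D$ the second equation says $h_{\bar z}=\frac i2\bar z\,\ov{zm}$. The right side is smooth and vanishes at $p$. So $h$ differs from a smooth function by a holomorphic function on the punctured disc. Since $zh$ is bounded, \eqref{eq:pole} follows.
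\end{proof}

To remove most of the freedom \eqref{eq:gauge}, we take $a\,\ed\bar z$ in the space $\mathcal A$ of antiholomorphic one-forms. We take $b$ and $\Phi$ of class $C^{1,1/2}$, and regard $(\F,\G)$ as a smooth map into sections of class $C^{0,1/2}$. Solutions of the system and of its linearisation are smooth by elliptic regularity. Let $\mathcal L$ be the derivative with respect to $(a,b,\Phi)$ at the model solution.

\begin{lemma}\label{lem:kernel}
The operator $\mathcal L$ is Fredholm with three-dimensional cokernel. Its kernel is five-dimensional, and is generated by $SU(2)$ and the constant transformations \eqref{eq:gauge}.
\end{lemma}

\begin{proof}
Up to a compact operator, $\mathcal L$ is $(\dot a,\dot b,\dot\Phi)\mapsto(\bar\partial\dot\Phi,\bar\partial\dot b)$. By Riemann--Roch its real index is
$$2\ga+2(\ga-1-2d)+4(d+1-\ga)=2 .$$
It remains to find the kernel. For an element of it, $h\in\K_D$ by Lemma \ref{lem:lin}. The variation $\dot\Phi=M\Phi_0$ with
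$$M=\begin{pmatrix}is&c\\-\bar c&-is\end{pmatrix}\qquad\text{has}\qquad h=is+\re(ce^{-2ix}).$$
By non-degeneracy we can subtract a unique such variation to make $h=0$. Then \eqref{eq:three} gives $k=-2f$, so $f$ is smooth across $D$, and $\dot a\,\ed\bar z=-\bar\partial f$. An antiholomorphic form which is $\bar\partial$-exact vanishes. So $\dot a=0$ and $f$ is constant.
\end{proof}

\subsection{Removing the zeros of $\Phi$}

\begin{proof}[Proof of Proposition \ref{prop:open}]
For $c\in\C^D$ put
$$F_c=\sum_{p\in D}c_p\,\chi_p\,z,\qquad\mu_c=\bar\partial F_c/\om .$$
Then $\mu_c$ vanishes near $P$. It is the variation of conformal structure given by the closed forms $\om+t\,\ed F_c$, which split the zeros in $D$. Choose a finite-dimensional real space $V$ of smooth Beltrami differentials vanishing near $P$, which contains every $\mu_c$ and maps onto the tangent space of $\T_\ga$. This is possible because a holomorphic quadratic differential that annihilates all Beltrami differentials supported away from $P$ is zero. The map $V\ni\mu\mapsto\Si_\mu\in\T_\ga$ is a submersion near $0$, so it is open there.

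The expression \eqref{eq:noether} defines three linear functionals of $(\F,\G)$. They are independent at the model solution, since $b_0M\Phi_0\not\equiv0$ for $M\neq0$. By Lemmata \ref{lem:noether}, \ref{lem:kernel} and \ref{lem:ift}, there is a smooth family $(a_\mu,b_\mu,\Phi_\mu)$ of solutions of \eqref{eq:sys}, defined for small $\mu\in V$ and passing through the model solution.

\medskip
\noindent\textbf{Claim:} $\Phi_\mu$ is nowhere zero for some arbitrarily small $\mu\in V$.

\medskip
Differentiate the family at $0$ in the direction $\mu_c$. Let $h$ be the resulting function in Lemma \ref{lem:lin} and $\la(c)=(\la_p)_{p\in D}$ its coefficients in \eqref{eq:pole}. The map $c\mapsto\la(c)$ is a real linear endomorphism of $\C^D$.

Suppose $\la(c)=0$, so that $h$ is smooth on $\Si$. Since $(\mu_c)_\zeta=(F_c)_{\zeta\bar\zeta}$, equation \eqref{eq:linh} shows that $h-i\re F_c\in\K_\emptyset$. By non-degeneracy this difference is a function of $x$, so its differential vanishes on $P$. Then \eqref{eq:pole} gives
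$$0=h_{\bar z}(p)=\tfrac i2\,\bar c_p\qquad\text{for all }p\in D .$$
So $c\mapsto\la(c)$ is an isomorphism, and we can choose $c$ with every $\la_p\neq0$.

For $\mu=t\mu_c$, the $e^*$-component of $\Phi_\mu$ is $t\sigma h+O(t^2)$, uniformly on $\Si$. The section $\sigma h$ is non-zero at the points of $D$. Hence $\Phi_\mu$ has no zero in a fixed neighbourhood of $D$ when $t\neq0$ is small. It has none elsewhere because it is close to $\Phi_0$. This proves the Claim.

\medskip
Having no zeros is an open condition on $\mu$. For such $\mu$, Lemma \ref{lem:equiv} gives a harmonic map $u:\Si_\mu\to\Sp^2$ of degree $d$, and
$$E''(u)\to4\int_\Si|b_0|^2|\Phi_0|^4=A(\om)\qquad\text{as }\mu\to0 .$$
With \eqref{eq:deg} this gives the energy estimate. It also gives $E'(u)\geq E''(u)>0$, so $u$ is not conformal.

Finally let $\dot u$ be a Jacobi field along $u$, and lift it to a variation $\dot\Phi$ of $\Phi_\mu$. Apply Lemma \ref{lem:equiv} to $\Phi_\mu+s\dot\Phi$. The tension field is $O(s^2)$, and hence so is $\G$. We obtain a solution $(\dot a,\dot b,\dot\Phi)$ of the system linearised at $(a_\mu,b_\mu,\Phi_\mu)$, where $\dot a\,\ed\bar z$ need not lie in $\mathcal A$. For small $\mu$, every $(0,1)$-form is an element of $\mathcal A$ plus some $(f_{\bar z}-\mu f_z)\ed\bar z$, because this holds for $\mu=0$ and surjectivity is an open condition. So an infinitesimal transformation \eqref{eq:gauge} moves $\dot a\,\ed\bar z$ into $\mathcal A$ without changing $\dot u$. By Lemma \ref{lem:kernel} and upper semicontinuity, the kernel at small $\mu$ has dimension at most five, and so it is still generated by the symmetries. Thus $\dot u$ is induced by a rotation.
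\end{proof}

\section{Density of non-degenerate models}\label{sec:dense}

\begin{proposition}\label{prop:dense}
For every $\Lambda<\infty$, the surfaces $\Si$ which underlie a non-degenerate model $(\Si,\om)$ with $A(\om)>\Lambda$ are dense in $\T_\ga$.
\end{proposition}

\subsection{One example}

Take the $\ga-1$ flat cylinders $[2\pi(j-1),2\pi j]\times\R/3\eps\Z$, $1\leq j\leq\ga-1$. Divide each boundary circle into the arcs $I_k=[(k-1)\eps,k\eps]$, $k=1,2,3$. Glue the arc $I_k$ at the right end of each cylinder by a translation to the arc $I_{4-k}$ at the left end of the next, in cyclic order. On each seam the six endpoints become one point, of cone angle $6\pi$. So $\om=\ed x+i\,\ed y$ has one double zero on each seam and no other zeros. The function $x$ is defined modulo $2\pi(\ga-1)$, and we obtain a model $(\Si^\eps,\om)$ of genus $\ga$.

\begin{lemma}\label{lem:example}
For small $\eps$ the model $(\Si^\eps,\om)$ is non-degenerate, and $h^0(\Si^\eps,\mathcal O(P))=1$.
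\end{lemma}

\begin{proof}
Let $\kappa\in\{0,1\}$ and $D\subset P$. Consider smooth functions $h$ on $\Si^\eps\sm D$ that satisfy \eqref{eq:pole} and
$$h_{\zeta\bar\zeta}+\kappa\re h=0 .$$
Let $\mathcal E_\kappa$ be the space of solutions of $H''+4\kappa\re H=0$ on the circle $\R/2\pi(\ga-1)\Z$. We claim that for small $\eps$ every such $h$ is a function of $x$ belonging to $\mathcal E_\kappa$. For $\kappa=1$ this is non-degeneracy. For $\kappa=0$ and $D=P$ it shows that a meromorphic function with at most simple poles on $P$, and no others, is constant.

Suppose the claim fails for fixed $\kappa$ and $D$ along a sequence $\eps\to0$. Let $H(x)$ be the mean of $h$ over the vertical circle at $x$, and let $N(x)$ be the mean of $|h-H|^2$. Subtracting an element of $\mathcal E_\kappa$, we may assume that $H$ is $L^2$-orthogonal to $\mathcal E_\kappa$. Rescale the coordinates at $P$ so that $\om=\eps z^2\ed z$, and define $\la_p$ using these coordinates, with $\la_p=0$ for $p\notin D$. We normalise $h$ by
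\begin{equation}\label{eq:norm}
\sum_p|\la_p|+\sup|H|+\sup N^{1/2}=1 .
\end{equation}
The suprema are finite, because $|h|^2=O(r^{-2/3})$ at flat distance $r$ from $P$.

\medskip
\noindent\emph{Step 1: the means.}
On each cylinder $H''+4\kappa\re H=0$. So a subsequence of the functions $H$ converges in $C^2$, on each closed interval, to a solution $H_0$. The derivative $H'$ does not jump at a seam. This follows from Green's formula on a thin strip about the seam, since $h$ is integrable and $\la_p/z$ has zero flux through the circles $|z|=\text{const}$. Hence $H_0'$ does not jump either.

\medskip
\noindent\emph{Step 2: the seams.}
Dilate the metric by $\eps^{-1}$ about the seam containing $p$. The resulting regions exhaust a fixed surface made of two half-infinite cylinders. Adding a point at each end gives a closed Riemann surface $T$ with one vertex, three edges and two faces, which is a torus.

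In the dilated metric $\Delta h=-4\kappa\eps^2\re h$, and $h$ is locally bounded in $L^2$. A subsequence therefore converges smoothly, away from $p$, to a harmonic function $h_0$. By \eqref{eq:norm} it is bounded at the two ends, so it extends over them. We may assume that $\la_p$ converges. On a fixed disc about $p$, the function $\tilde h=h-\la_p/z$ solves
$$\tilde h_{z\bar z}=-\kappa\eps^2|z|^4\re h .$$
The right side tends to zero in $L^2$ and the boundary values converge, so $\tilde h$ converges uniformly. The right side then tends to zero uniformly, so $\tilde h$ converges in $C^1$.

If $p\notin D$, then $h_0$ is harmonic on $T$ and hence constant. If $p\in D$, then $h_0$ satisfies \eqref{eq:pole}. So $\bar\partial h_0$ is an antiholomorphic one-form on a torus with a zero at $p$, and it vanishes identically. Then $h_0$ is an elliptic function with at most one simple pole, and again it is constant.

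It follows that $\la_p\to0$, that $H_0$ is continuous across the seam, and that $N\to0$ uniformly within distance $\eps$ of the seam. Together with Step 1 this shows $H_0\in\mathcal E_\kappa$. By orthogonality $H_0=0$.

\medskip
\noindent\emph{Step 3: the cylinders.}
The function $h-H$ solves the same equation as $h$ and has mean zero on each vertical circle. By Wirtinger's inequality,
$$N''\geq2\Big(\big(\tfrac{2\pi}{3\eps}\big)^2-4\Big)N\geq0$$
on each cylinder, for small $\eps$. By Step 2 and convexity, $\sup N\to0$. All three terms of \eqref{eq:norm} now tend to zero, which is a contradiction.
\end{proof}

\subsection{Moving the example}

Let $(\Si,\om)$ be any model. Choose real closed one-forms $\eta_1,\dots,\eta_l$ which vanish near $P$ and represent a basis of $H^1(\Si,P;\R)$. For small $t\in\R^l$ the closed form
$$\om_t=\om+i\sum_jt_j\eta_j$$
is holomorphic for a unique complex structure, which agrees with the original one near $P$. It defines a model with the same function $x$. In period coordinates these are all the nearby points of $\mathcal H$ whose relative periods have the same real parts as those of $\om$.

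\begin{lemma}\label{lem:analytic}
Near $t=0$, the set of $t$ for which $\om_t$ is degenerate is the zero set of a real-analytic function.
\end{lemma}

\begin{proof}
Fix $D\subset P$. For $(\la,\tilde h)\in\C^D\oplus C^{2,1/2}(\Si,\C)$ put $h=\tilde h+\sum_{p\in D}\la_p\chi_p/z$, and define
$$T_t(\la,\tilde h)=\Big((\tilde h_{\bar z}(p))_{p\in D},\ (\Delta_th+4\re h)\,\ed A_t\Big).$$
Here $\Delta_t$ and $\ed A_t$ belong to the metric $|\om_t|^2$. The second entry is computed away from $P$, and it extends to a two-form of class $C^{0,1/2}$ on $\Si$. The operators $T_t$ are Fredholm and depend analytically on $t$. By elliptic regularity the kernel of $T_t$ is the space $\K_D$ of $\om_t$.

Restrict $T_t$ to a closed complement of the fixed space $\mathrm{span}_\R\{i,\cos2x,\sin2x\}$. A Lyapunov--Schmidt reduction identifies the kernel of the restriction with the kernel of a real matrix $R_D(t)$, which is analytic near $t=0$. The product over $D$ of $\det(R_D(t)^\top R_D(t))$ is the required function.
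\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
Start from the model $(\Si^\eps,\om)$ of Lemma \ref{lem:example}. Let $\mathcal H^\circ$ be its connected component in $\mathcal H$, and $\mathcal H^\circ_1=\mathcal H^\circ\cap\mathcal H_1$.

\medskip
\noindent\emph{Step 1: the surfaces underlying $\mathcal H^\circ$ are dense.}
The bundle $\mathcal O(P)$ is a square root of $K$ with $h^0=1$. As $\T_\ga$ is simply connected, it extends to a holomorphic family of square roots over $\T_\ga$. The parity of $h^0$ is constant in such a family \cite{At71}, so $h^0\geq1$ everywhere. Remove from $\T_\ga$ the analytic set where $h^0\geq2$. From what remains, remove the analytic set where the section has a multiple zero. Neither set contains $\Si^\eps$, so we are left with a connected open dense set $\T'$. The squares of the non-zero sections form a $\C^*$-bundle over $\T'$. It is connected and contains $(\Si^\eps,\om)$, so its image in $\mathcal H$ lies in $\mathcal H^\circ$.

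\medskip
\noindent\emph{Step 2: a dense orbit.}
A proper complex subspace of $H^1(\Si^\eps,P;\C)$ defined over $\R$ contains $[\om_t]$ only for a null set of $t$, because the imaginary parts of the classes $[\om_t]$ fill an open set. By Theorem \ref{thm:EMM}, for almost every small $t$ the orbit closure of the unit area rescaling of $\om_t$ has full dimension. It is then open and closed, so it equals $\mathcal H_1^\circ$. Fix such a $t$, small enough that $\om':=\om_t$ is non-degenerate. This is possible by Lemma \ref{lem:analytic}.

Let $G$ be the connected group of maps $(x,y)\mapsto(x,rx+sy)$ with $r\in\R$ and $s>0$. It preserves the real parts of all periods, so it takes models to models. Up to sign and scale, $G$ is the lower triangular subgroup of $SL(2,\R)$. Hence the unit area rescalings of the forms $\pm g\om'$, $g\in G$, are dense in $\mathcal H_1^\circ$.

Near any of its points, the orbit $G\om'$ lies in the family of Lemma \ref{lem:analytic} based at that point, with parameter depending analytically on $g$. So $\{g\in G:g\om'\text{ is degenerate}\}$ is locally the zero set of an analytic function. It omits the identity and $G$ is connected, so it is nowhere dense. Changing the sign of a form does not affect non-degeneracy. Thus the unit area rescalings of non-degenerate models are dense in $\mathcal H_1^\circ$.

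\medskip
\noindent\emph{Step 3: large area.}
If $\hat\om$ is the unit area rescaling of a model of area $A\leq\Lambda$, then $\sqrt A\,[\re\hat\om]\in H^1(\Si;2\pi\Z)$. In a bounded period chart only finitely many lattice points can occur. So $[\re\hat\om]$ lies on one of finitely many lines in $H^1(\Si;\R)$, and such $\hat\om$ form a nowhere dense set. The rescalings of the non-degenerate models with $A(\om)>\Lambda$ are therefore still dense in $\mathcal H^\circ_1$. By Step 1 their underlying surfaces are dense in moduli space and hence, with all markings, in $\T_\ga$.
\end{proof}

\section{Energy expansions for odd maps}\label{sec:exp}

In this section $\Si$ is hyperelliptic, and local coordinates at points of $W$ satisfy $z\circ\iota=-z$. The first lemma is an equivariant form of the strict inequality of Brezis--Coron \cite{BC83} and Jost \cite{J84} for attaching a bubble.

\begin{lemma}\label{lem:glue}
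If $u\in\CC_j$ is harmonic and $j\leq\ga-2$, then there is $v\in\CC_{j+1}$ with $E''(v)<E''(u)$.
\end{lemma}

\begin{proof}
Replacing $u$ by $1/u$ if necessary, $u$ vanishes at $\ga+1$ or more points of $W$. Near each of them $u_{\bar z}$ is an even function, so a zero there has multiplicity at least two. Since $u$ is not holomorphic, $\bar\partial u$ has at most $2\ga-2$ zeros with multiplicity. So there is $p\in W$ with $u(p)=0$ and $\beta:=u_{\bar z}(p)\neq0$.

Let $\chi$ be a radial cut-off equal to one near $p$ and supported where $u$ is finite. Put $\psi=\beta\chi/z$ and $v_t=u+t\psi$ for $t>0$. This is a smooth odd map into $\Sp^2$. It has one new pole, of local degree $+1$, so $\deg v_t=j+1$. Also $n(v_t)\geq\min\{n(u)+1,\ga\}>j+1$. Thus $v_t\in\CC_{j+1}$.

Away from $p$ the derivative $\psi_{\bar z}$ is bounded. Moreover $\psi$ is integrable and $\varrho$ is Lipschitz. Dominated convergence gives
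$$\lim_{t\downarrow0}\frac{E''(v_t)-E''(u)}t=2\re\int\Big(\varrho(u)\,\ov{u_{\bar z}}\,\psi_{\bar z}+\varrho_w(u)|u_{\bar z}|^2\psi\Big).$$
By \eqref{eq:hm} the integrand is $\partial_{\bar z}\big(\varrho(u)\ov{u_{\bar z}}\,\psi\big)$ away from $p$. By Stokes' theorem the limit is $-2\pi\varrho(0)|\beta|^2<0$.
\end{proof}

\begin{proposition}\label{prop:strict}
$E_*<4\pi$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of a differential.}
Write $\Si$ as the curve $Y^2=XQ_1(X)Q_2(X)$, where $Q_1$ and $Q_2$ are monic of degree $\ga$. Let $p_\infty\in W$ be the point over $X=\infty$. Near it we use the coordinate with $X=z^{-2}$ and $Y\sim z^{-2\ga-1}$, and we write $B_r=\{|z|<r\}$. The odd one-forms
$$\theta_k=\frac{Q_k(X)\,\ed X}{2Y},\qquad k=1,2,$$
are holomorphic away from $p_\infty$, and near $p_\infty$ they equal $(-z^{-2}+\text{holomorphic})\,\ed z$. Hence there are real numbers $I_k$ with
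\begin{equation}\label{eq:fp}
\int_{\Si\sm B_r}|\theta_k|^2=\pi r^{-2}+I_k+O(r^2).
\end{equation}
Now $\theta_1\theta_2=\ed X^2/4X$, and $\Si\sm B_r$ covers the disc $|X|\leq r^{-2}$ twice. Therefore $\int_{\Si\sm B_r}|\theta_1||\theta_2|=\pi r^{-2}$ exactly, and
$$I_1+I_2=\int_\Si\big(|\theta_1|-|\theta_2|\big)^2>0 .$$
The inequality is strict because $Q_1$ and $Q_2$ have different roots. After relabelling, $I:=I_1>0$. Put $\theta=\theta_1$, and let $p_1,\dots,p_\ga\in W$ be the points over the roots of $Q_1$. The form $\theta$ vanishes at these points.

\medskip
\noindent\emph{Step 2: the test function.}
The holomorphic one-forms on $\Si$ are $R(X)\,\ed X/Y$ with $\deg R\leq\ga-1$, so no non-zero one vanishes at all the $p_i$. By Serre duality $H^1(\Si,\mathcal O(p_1+\dots+p_\ga))=0$. We can therefore solve
$$\bar\partial f=\bar\theta\qquad\text{on }\Si\sm\{p_1,\dots,p_\ga,p_\infty\},$$
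with $f-1/\bar z$ smooth near $p_\infty$ and $f-\la_i/z$ smooth near $p_i$, for some $\la_i\in\C$. Indeed, after subtracting a cut-off of $1/\bar z$ from $f$, the right side becomes a smooth form. Replace $f$ by its odd part. Near $p_\infty$ we then have
$$f=\frac1{\bar z}+c_1z+c_2\bar z+O(|z|^3).$$
The form $f\theta$ is smooth at the $p_i$, so Stokes' theorem gives
$$\int_{\Si\sm B_r}|\theta|^2=-\frac1{2i}\oint_{\partial B_r}f\theta=\pi r^{-2}+\pi c_1+O(r^2).$$
Comparing with \eqref{eq:fp}, $\pi c_1=I$.

\medskip
\noindent\emph{Step 3: the expansion.}
For $t>0$ the map $v=tf$ is a smooth odd map into $\Sp^2$. Since $\varrho\leq4$,
\begin{equation}\label{eq:out}
E''(v;\Si\sm B_r)\leq4t^2\big(\pi r^{-2}+I+O(r^2)\big),\qquad E'(v;B_r)\leq t^2O(r^2).
\end{equation}
For small $r$, the function $f$ maps $B_r$ diffeomorphically, reversing orientation, onto the exterior of the curve $f(\partial B_r)$. On $\partial B_r$ the first Fourier coefficient of $f$ is $r^{-1}+c_1r+O(r^3)$, and the rest of the Fourier series is $O(r)$ in $C^1$ as a function of the angle. So this curve encloses Euclidean area $\pi r^{-2}+2I+O(r^2)$. Hence
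\begin{equation}\label{eq:in}
E''(v;B_r)-E'(v;B_r)=4\pi-4t^2\big(\pi r^{-2}+2I+O(r^2)\big)+O_r(t^4).
\end{equation}
Adding \eqref{eq:out} and \eqref{eq:in} gives
$$E''(v)\leq4\pi-4t^2\big(I+O(r^2)\big)+O_r(t^4).$$
Fixing first $r$ and then $t$ small, we obtain $E''(v)<4\pi$.

Let $k\leq\ga$ be the number of non-zero $\la_i$. The poles of $v$ are the corresponding $k$ points, each of local degree $+1$, and $p_\infty$, of local degree $-1$. So $\deg v=k-1$ and $n(v)=k+1$. Since $E''(v)<4\pi$ we have $k\geq1$. Thus $v\in\CC_{k-1}$.
\end{proof}

\appendix

\section{An implicit function theorem with conservation laws}

The following standard device handles a cokernel that is forced by symmetry.

\begin{lemma}\label{lem:ift}
Let $\mathcal X$ and $\mathcal Y$ be Banach spaces, and let $F$ be a smooth map from a neighbourhood of $(0,\xi_0)\in\R^l\times\mathcal X$ to $\mathcal Y$ with $F(0,\xi_0)=0$. Suppose that $D_\xi F(0,\xi_0)$ is Fredholm with three-dimensional cokernel. Suppose also that there are bounded linear maps $\ell_\xi:\mathcal Y\to\R^3$, continuous in $\xi$, such that $\ell_{\xi_0}$ is onto and $\ell_\xi F(t,\xi)=0$ for all $(t,\xi)$. Then there is a smooth map $\xi(t)$, defined for small $t$, with $\xi(0)=\xi_0$ and $F(t,\xi(t))=0$.
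\end{lemma}

\begin{proof}
The identity $\ell_\xi F=0$ shows that the range of $D_\xi F(0,\xi_0)$ lies in $\ker\ell_{\xi_0}$. Both have codimension three, so they coincide. Let $C$ be a complement. The usual implicit function theorem gives a smooth $\xi(t)$ with $F(t,\xi(t))\in C$. For $\xi$ near $\xi_0$ the map $\ell_\xi$ is injective on $C$, so $F(t,\xi(t))=0$.
\end{proof}

\begin{lemma}\label{lem:alpha}
A non-degenerate harmonic map $u:\Si\to\Sp^2$ is the smooth limit of a family of $\al$-harmonic maps as $\al\downarrow1$.
\end{lemma}

\begin{proof}
View $\Sp^2$ in $\R^3$. For a small section $\xi$ of $u^*T\Sp^2$ of class $C^{2,1/2}$, put $v=(u+\xi)/|u+\xi|$. Orthogonal projection gives an isomorphism $\Pi_\xi:v^*T\Sp^2\to u^*T\Sp^2$. Define
$$F(\al-1,\xi)=\Pi_\xi\Big(\operatorname{div}\big((2+|\nabla v|^2)^{\al-1}\nabla v\big)\Big)^\top,\qquad\ell_\xi(Z)=\int_\Si v\times\Pi_\xi^{-1}Z\,\ed\Si,$$
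where $\top$ denotes the component tangent to $\Sp^2$ at $v$, and $F$ takes values in sections of class $C^{0,1/2}$. Integration by parts gives $\ell_\xi F=0$, and $\ell_0$ is onto because $u$ is not constant. Up to sign $D_\xi F(0,0)$ is the Jacobi operator, which is self-adjoint with three-dimensional kernel. Lemma \ref{lem:ift} gives $\al$-harmonic maps converging to $u$ in $C^{2,1/2}$. By Schauder estimates they converge smoothly.
\end{proof}

\end{document}
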